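\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\spec}{spec}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bj}{\mathbf{j}}

\title[From flux identities to decay]
{From flux identities to decay: the Teukolsky system on Kerr--AdS black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider gravitational perturbations of a Kerr--AdS black hole satisfying the Hawking--Reall bound, with the conformal metric fixed at infinity. We prove that every smooth solution of the Teukolsky system is bounded and decays logarithmically in time, with a loss of derivatives. The proof uses neither a coercive energy nor a description of the trapped set. The Teukolsky--Starobinsky identities give a sign condition for the resolvent on the real axis, and the maximum principle turns this into a polynomial bound for its integral.
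\end{abstract}

\maketitle

\section{Introduction}

Light rays can be stably trapped between an anti-de Sitter black hole and the conformal boundary, so waves outside such a hole should decay only logarithmically. For scalar waves this picture has been confirmed. Holzegel--Smulevici proved logarithmic decay on Kerr--AdS black holes below the Hawking--Reall bound \cite{HS1}, and used quasimodes to show that the rate is optimal \cite{HS2}. Gannot \cite{Ga1}, \cite{Ga2} showed that on Schwarzschild--AdS quasimodes produce resonances exponentially close to the real axis. For scalar resolvent bounds on more general spacetimes see \cite{Ga3}.

Scalar waves are a model for perturbations of the black hole itself. The gauge invariant curvature components of such a perturbation solve two Teukolsky equations, which are coupled at infinity when the conformal metric there is fixed. Graf--Holzegel \cite{GH1} proved that every real mode of this system is stationary with respect to the generator of the horizon. They excluded all non-decaying modes when, in addition to the Hawking--Reall bound $a\le r_+^2$, either $a\le 1/20$ or $a\le r_+^2/4$. They also posed the problem of proving logarithmic decay under the Hawking--Reall bound alone, and solved it for $a=0$ in \cite{GH2}. To our knowledge, not even boundedness has been shown for any $a\ne0$. Some restriction on the parameters is necessary, since Graf \cite{Gr} found stationary modes for parameters accumulating at the threshold $a=r_+^2$; see also \cite{CDHLS}, \cite{Do}, \cite{GHIW}.

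In this paper we solve the problem of Graf--Holzegel in the whole range $a\le r_+^2$. We show that smooth solutions satisfy
\[
\|w(\tau)\|_{C^j}\le C_{jk}\,(\log(2+\tau))^{-k}\,\|w(0)\|_{C^{k+N_j}},\qquad j,k\ge0,
\]
up to the horizon and the conformal boundary; the precise statement is Theorem \ref{thm:decay}. For $a=0$ the logarithm cannot be improved \cite{GH2}. We do not prove a lower bound for $a\neq0$, optimize the loss $N_j$, or estimate the metric perturbation.

The difficulty is that the system has no evident positive energy. An exponential resolvent bound, which gives logarithmic decay for scalar waves as in \cite{Bu}, then says nothing about high frequencies at late times. We replace the energy by a second property of the resolvent: although it may be exponentially large on the real axis, its \emph{integral} grows only polynomially (Theorem \ref{thm:res}). As in the passage from quasimodes to resonances \cite{TZ}, \cite{Ga2}, and in the bounds for most frequencies of \cite{LSW}, we combine an exponential a priori bound with a maximum principle. The self-adjoint bound used in those works is not available here. We use instead the sign of the flux through the horizon, which makes a symmetrized resolvent behave like a Herglotz function, together with the classical weak $L^1$ estimate for such functions (see \cite{AENSS} for operator versions).Several ingredients come from \cite{GH1}: the use of Teukolsky--Starobinsky conservation laws at real frequencies, the treatment of the stationary frequency by a Hardy inequality and an angular eigenvalue bound, and the deformation to $a=0$. We need the stationary estimate in the full range of parameters, and obtain it from different comparison functions.

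\subsection{The Teukolsky system}\label{sect:system}

Normalize the cosmological constant to be $-3$. Fix $r_+>0$ and $0\le a<1$ with
\begin{equation}\label{eq:HR}
a\le r_+^2 .
\end{equation}
Set $\Xi=1-a^2$, $b=1+a^2$, and $2M=r_+^3+br_++a^2/r_+$. Then $r_+$ is the largest root of $\Delta_r=r^4+br^2-2Mr+a^2$, and it is simple. With $\Sigma=r^2+a^2\cos^2\vartheta$ and $\Delta_\vartheta=1-a^2\cos^2\vartheta$, the Kerr--AdS metric is
\[
-\frac{\Delta_r}{\Sigma}\Big(dt-\frac{a\sin^2\vartheta}{\Xi}d\varphi\Big)^2+\frac{\Sigma}{\Delta_r}dr^2+\frac{\Sigma}{\Delta_\vartheta}d\vartheta^2+\frac{\Delta_\vartheta\sin^2\vartheta}{\Sigma}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\varphi\Big)^2 .
\]
The time coordinate of \cite{GH1} is $\Xi t$. We use the variables $x=-1/r\in[x_+,0]$ and $y=-\cos\vartheta$, the polynomials
\[
\Delta(x)=1+bx^2+2Mx^3+a^2x^4,\qquad D(y)=(1-y^2)(1-a^2y^2),
\]
and the ingoing coordinates $v=t+\int_0^x(1+a^2x^2)\Delta^{-1}dx$, $\phi=\varphi+\int_0^xa\Xi x^2\Delta^{-1}dx$.

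If $\alpha^{[\pm2]}$ are the Teukolsky quantities of \cite[Section 1.1]{GH1}, set
\[
w_+=r^{-3}\Delta_r^2\,\alpha^{[+2]},\qquad w_-=r^5\Delta_r^{-2}\,\overline{\alpha^{[-2]}} .
\]
Both have spin weight two on the sphere. Write $\omega=i\partial_v$, $m=-i\partial_\phi$, and
\[
K=\omega+\kappa x^2,\qquad \kappa=a^2\omega-a\Xi m,\qquad H=\Xi m-a\omega(1-y^2).
\]
Define
\begin{align*}
L_+&=\Delta\partial_x^2-(\Delta'+2iK)\partial_x+3iK'+\tfrac12\Delta'',\\
L_-&=\Delta\partial_x^2+(3\Delta'-2iK)\partial_x-5iK'+\tfrac52\Delta'',\\
A(\omega)&=-\partial_yD\partial_y+D^{-1}(H+D')^2-4H'-\tfrac32D'' .
\end{align*}
The Teukolsky equations and the conformal boundary conditions of \cite{GH1} become
\begin{gather}
(L_\pm-A(\omega))w_\pm=0,\label{eq:teuk}\\
w_+=w_-,\qquad(\partial_x-i\omega)(w_++w_-)=0\qquad\text{at }x=0.\label{eq:bc}
\end{gather}

Fix a time function $t_*$ with spacelike level sets, such that $t_*-v$ is a smooth function of $x\in[x_+,0]$ and $t_*=t$ near $x=0$. A \emph{smooth solution} is a solution $w=(w_+,w_-)$ in $\{t_*\ge0\}$ which is smooth up to $x=x_+$ and $x=0$. Let $\|w(\tau)\|_j$ be the supremum over $\{t_*=\tau\}$ of its derivatives of order at most $j$. The system is a hyperbolic mixed problem, with a Dirichlet condition for $w_+-w_-$ and a Neumann condition for $w_++w_-$. It is well-posed (\cite[Section 1.1]{GH1}, \cite[Theorem 2.3]{Wa}), and the standard energy estimates with Sobolev embedding give
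\begin{equation}\label{eq:wp}
\|w(\tau)\|_j\le C_je^{C_j\tau}\|w(0)\|_{j+3}.
\end{equation}

We use one further result from \cite[Section 1.3]{GH1}: \emph{if $a=0$ and $r_+\ge M$, there is no nonzero smooth solution proportional to $e^{-i\omega v}$ with $\Im\omega>0$.}

\subsection{The radial problem}

Now let $m\in\mathbb Z$ and $\Im\omega\ge0$, and replace $A(\omega)$ by a number $\lambda\in\mathbb C$. Set
\begin{gather*}
\Theta=1+|\omega|+|m|,\qquad\Lambda=\Theta+|\lambda|^{1/2},\\
\omega_+=\frac{a\Xi}{r_+^2+a^2},\qquad\mu=\omega-m\omega_+,\qquad\sigma=-\frac{2iK(x_+)}{\Delta'(x_+)} .
\end{gather*}
Then $K(x_+)=(1+a^2x_+^2)\mu$, so $\Re\sigma\ge0$. Condition \eqref{eq:HR} gives $0\le\omega_+\le1-a$. The positive constants $c,C,N$ change from line to line. Unless we say otherwise they depend only on the black hole, locally uniformly.

Let $\cX=\{w\in C^3([x_+,0]):\Delta w''\in C^2\}$ and $\bj w=(w,w',w'')(x_+)$. We have
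\begin{equation}\label{eq:diff}
\partial_x^j(L_\pm-\lambda)w=\Delta w^{(j+2)}+\big((j+1\mp2)\Delta'-2iK\big)w^{(j+1)}+O(\Lambda^2)\sum_{i\le j}|w^{(i)}| .
\end{equation}
If $j\ge2$ and $\Re\sigma>-1$, the coefficient $\rho$ of $w^{(j+1)}$ has positive real part at $x_+$. The equation $\Delta z'+\rho z=g$ then has a unique continuous solution for each continuous $g$, and $z$ is as smooth as $g$. By Volterra iteration, $w\mapsto(\bj w,\partial_x^2(L_\pm-\lambda)w)$ is an isomorphism $\cX\to\mathbb C^3\oplus C^0$, and $w$ is smooth whenever $(L_\pm-\lambda)w$ is.

The values at $x_+$ of $(L_\pm-\lambda)w$ and its first derivative are $\mathbf R_\pm\bj w$, where
\[
\mathbf R_\pm=\begin{pmatrix}-\lambda+O(\Theta)&(\sigma+1\mp2)\Delta'(x_+)&0\\ O(\Theta)&-\lambda+O(\Theta)&(\sigma+2\mp2)\Delta'(x_+)\end{pmatrix}.
\]
Thus $L_\pm-\lambda:\cX\to C^2$ has index one. Let $e_\pm$ be the element of its kernel for which $\bj e_\pm$ is the vector product of the rows of $\mathbf R_\pm$. It is holomorphic in $(\omega,\lambda)$, and it spans the kernel unless it vanishes, in which case the kernel has dimension two. We have $|e_-(x_+)|\ge c$ and
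\begin{equation}\label{eq:jet}
\bj e_+=\big(\sigma(\sigma-1)\Delta'(x_+)^2,\ O(|\sigma|\Lambda^2),\ \lambda^2+O(\Theta|\lambda|+\Theta^2)\big).
\end{equation}

Set $E=\exp(-i\int_0^xK\Delta^{-1}dx)$ and $u_\pm=\Delta^{\mp1}Ew_\pm$. Then
\begin{equation}\label{eq:schr}
\begin{gathered}
\Delta^{\mp1}E(L_\pm-\lambda)w_\pm=(\Delta u_\pm')'-V_\pm u_\pm,\\
V_\pm=\lambda-\Delta^{-1}(K\mp i\Delta')^2\mp4iK'-\tfrac32\Delta'',
\end{gathered}
\end{equation}
and \eqref{eq:bc} reads $u_+(0)=u_-(0)$, $u_+'(0)=-u_-'(0)$. Among pairs $u=(u_+,u_-)$ of homogeneous solutions, let $\cL_b$ consist of those satisfying these boundary conditions, and $\cL_h$ of those with $w_\pm\in\cX$. Define
\[
F(\omega,\lambda)=(u_+u_-)'(0),\qquad u_\pm=\Delta^{\mp1}Ee_\pm .
\]
Then $F\ne0$ if and only if $\cL_h\cap\cL_b=0$. In that case the problem $(L_\pm-\lambda)w_\pm=f_\pm$ with the conditions \eqref{eq:bc}, which has index zero, has a holomorphic solution operator
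\[
G(\omega,\lambda):C^2\oplus C^2\to\cX\oplus\cX .
\]

\subsection{The flux}

Since $\Delta$ is quartic and $K$ is quadratic, Leibniz' rule gives the Teukolsky--Starobinsky identity $\partial_x^4L_+=L_-\partial_x^4$. Hence
\[
\cT u=\Delta E\,\partial_x^4(E^{-1}\Delta u)
\]
maps solutions of the $+$ equation in \eqref{eq:schr} to solutions of the $-$ equation. If $L_+w=\lambda w$, the numbers $w_j=w^{(j)}(0)$ satisfy
\begin{align*}
w_2&=2i\omega w_1+(\lambda-b)w_0,\\
w_3&=2i\omega w_2+(\lambda+b)w_1-6(M+i\kappa)w_0,\\
w_4&=2i\omega w_3+(\lambda+b)w_2-8i\kappa w_1-12a^2w_0,\\
w_5&=2i\omega w_4+(\lambda-b)w_3+6(M-i\kappa)w_2-12a^2w_1 .
\end{align*}
The Cauchy data of $u$ and $\cT u$ at $x=0$ are $(w_0,w_1-i\omega w_0)$ and $(w_4,w_5-i\omega w_4)$. They are therefore related by the matrix
\begin{equation}\label{eq:T}
T=\begin{pmatrix}T_0-i\nu&iT_1\\ iT_2&T_0+i\nu\end{pmatrix},\qquad\nu=12M\omega,
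\end{equation}
where
\begin{align*}
T_0&=8\omega^4-8\lambda\omega^2+20\kappa\omega+\lambda^2-b^2-12a^2,\\
T_1&=-8\omega^3+4(\lambda+b)\omega-8\kappa,\\
T_2&=8\omega^5-4(3\lambda-b)\omega^3+32\kappa\omega^2+4(\lambda^2-b\lambda-6a^2)\omega-12(\lambda-b)\kappa .
\end{align*}
Its determinant is $\cC=\cB+\nu^2$, where $\cB=T_0^2+T_1T_2$. In agreement with \cite[(2.21), (2.22)]{DS},
\begin{equation}\label{eq:B}
\begin{split}
\cB={}&(\lambda^2-b^2-12a^2)^2+96(\lambda-b)(a^2\omega^2+\kappa^2)\\
&-8\kappa\omega\big((\lambda-b)(5\lambda+b)+36a^2\big)+144\kappa^2\omega^2 .
\end{split}
\end{equation}

Let $\cT^\sharp$ map solutions of the $-$ equation to solutions of the $+$ equation by the adjugate of $T$, so that $\cT^\sharp\cT=\cC$. On pairs of solutions define
\[
\cS(u_+,u_-)=(\cT^\sharp u_--i\nu u_+,\ \cT u_++i\nu u_-).
\]
Then $\cS^2=\cB$. For real $\omega$ and $\lambda$ we have $V_-=\overline{V_+}$, so the Hermitian pairing
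\[
[u,\tilde u]=-i\Delta\sum_\pm\big(u_\pm\overline{\tilde u_\mp'}-u_\pm'\overline{\tilde u_\mp}\big)
\]
is independent of $x$. We call $\mathfrak q(u)=[u,\cS u]$ the flux.

\begin{lem}\label{lem:flux}
Let $\omega,\lambda$ be real. Then $\mathfrak q$ is real-valued and vanishes on $\cL_b$. Suppose that $\cB>0$ and $\mu\ne0$, and let $e=\Delta^{-1}Ee_+$. Then $\cL_h$ consists of the pairs $u=(s_1e,s_2\cT e)$ with $s_1,s_2\in\mathbb C$, and
\[
\mathfrak q(u)=2\,\cC K(x_+)\big(|s_1+i\nu s_2|^2+\cB|s_2|^2\big).
\]
\end{lem}

\begin{proof}
That $\mathfrak q$ is real follows from \eqref{eq:T} by evaluating at $x=0$. If $u\in\cL_b$ has Cauchy data $(p_0,\pm p_1)$ there, then $\cS u$ has Cauchy data $(T_0p_0+iT_1p_1,\ \pm(iT_2p_0+T_0p_1))$. So $\cS$ preserves $\cL_b$, on which the pairing vanishes identically.

If $\cB>0$, then $\cT$ is invertible. It preserves smoothness of $w$, which gives the description of $\cL_h$. As $\sigma\in i\mathbb R\setminus0$, the equation $L_+w=\lambda w$ has a second solution equal to $(x-x_+)^{2-\sigma}$ times an analytic function which is nonzero at $x_+$. The map $\cT$ multiplies Wronskians by $\cC$. Applying this to the two solutions as $x\to x_+$ gives
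\[
\cC\,e_+(x_+)=\Delta'(x_+)^4(\sigma-1)\sigma(\sigma+1)(\sigma+2)\,e_+^{(4)}(x_+).
\]
Using \eqref{eq:jet} and $\bar\sigma=-\sigma$, we find
\[
-i\Delta\big(e\,\overline{(\cT e)'}-e'\,\overline{\cT e}\big)=-i(2-\sigma)\Delta'(x_+)\,e_+(x_+)\overline{e_+^{(4)}(x_+)}=2\,\cC K(x_+).
\]
Since $\cS u=((\cC s_2-i\nu s_1)e,\ (s_1+i\nu s_2)\cT e)$, the formula follows.
\end{proof}

Write $U=(u_+,\Delta u_+',u_-,\Delta u_-')$. In terms of $U(x)$, the map $\cS$ is a matrix whose entries are polynomials in $\omega,m,\lambda,x,\Delta^{-1}$. Multiplying it by the constant matrix of the pairing, we obtain a matrix $\bQ(x)$ of the same kind. For real $\omega,\lambda$ it is Hermitian, and
\begin{equation}\label{eq:Q}
\mathfrak q(u)=U(x)^*\bQ(x)U(x),\qquad|\bQ(x)^{-1}|\le C|\cB|^{-1}|\bQ(x)| .
\end{equation}

\subsection{The angular operator}

Write $A(\omega)=A_0+\omega A_1+\omega^2A_2$. The operator $A_0$ is self-adjoint and elliptic: it is the spin-weighted Laplacian of the smooth metric $D^{-1}dy^2+\Xi^{-2}Dd\phi^2$, plus a smooth potential. On sections with azimuthal number $m$, the other two terms are multiplication by
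\[
A_1=-2a\,\frac{\Xi m+D'}{1-a^2y^2}-8ay,\qquad A_2=\frac{a^2(1-y^2)}{1-a^2y^2}.
\]
Hence every point of the numerical range of $A(\omega)$ has the form
\begin{equation}\label{eq:range}
\lambda=\lambda_0+\lambda_1\omega+\theta\omega^2,\qquad\lambda_0\ge-C,\quad|\lambda_1|\le C(1+|m|),\quad0\le\theta\le a^2,
\end{equation}
with real coefficients. Note also that on $[x_+,0]$,
\begin{equation}\label{eq:timelike}
(1+a^2x^2)^2-a^2\Delta=\Xi(1+a^2x^2)-2Ma^2x^3>0 .
\end{equation}
For fixed $m$ and real $\omega$ the eigenvalues are simple. The eigenfunctions are $(1-y)^{|m-2|/2}(1+y)^{|m+2|/2}$ times analytic functions. If $\psi=D^{-1}e^{-\int_0^yH/D}\,W$, then
\begin{equation}\label{eq:W}
\frac{A(\omega)\psi}{\psi}=-\frac{DW''-(D'+2H)W'+(3H'+\frac12D'')W}{W}.
\end{equation}

The next lemma is the classical positivity of the angular Teukolsky--Starobinsky constant.

\begin{lem}\label{lem:Bpos}
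If $\omega$ is real and $\lambda\in\spec A(\omega)$, then $\cB>0$.
\end{lem}

\begin{proof}
By \eqref{eq:W}, the eigenvalue equation is $L_+W=\lambda W$ after the replacement of $(\Delta,iK,\lambda)$ by $(D,H,-\lambda)$. This amounts to replacing $(b,M,i\omega,i\kappa,\lambda)$ by $(-b,0,H(0),a\omega,-\lambda)$. Since $aH(0)=-\kappa$, the expression \eqref{eq:B} is unchanged, and $T$ becomes a real matrix with equal diagonal entries and determinant $\cB$. The $-$ equation becomes the eigenvalue equation reflected by $y\mapsto-y$.

For a real eigenfunction $\psi$, the function $W$ is analytic on $[-1,1]$ and vanishes at $\pm1$ to order $\max(2\mp m,0)$. So it is not a cubic polynomial, and $\tilde\psi=De^{-\int_0^yH/D}W^{(4)}$ is nonzero. It vanishes at $\pm1$ to order at least $|m\pm2|/2$. Thus $\tilde\psi(-y)=\varrho\psi(y)$ with $\varrho\in\mathbb R\setminus0$. This makes $\varrho$ an eigenvalue of $\operatorname{diag}(1,-1)T$, which has trace zero and determinant $-\cB$. Hence $\cB=\varrho^2$.
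\end{proof}

\begin{lem}\label{lem:ang}
With $\lambda_*=1-6a+a^2$,
\[
A(m\omega_+)\ge\lambda_*+(1-a)^2\big(m^2+\max(|m|-2,0)\big).
\]
\end{lem}

\begin{proof}
By the symmetry $(\omega,m,y)\mapsto(-\omega,-m,-y)$ we may assume that $m\ge0$. Set $\epsilon=1-a$, so that $0\le\omega=m\omega_+\le\epsilon m$. Since $C_c^\infty(-1,1)$ is a form core, it suffices to bound \eqref{eq:W} from below for a single positive function $W$.

For $m\ge2$ take $W=(1+y)^{m+2}(1+ay)^{1-m}$. Then \eqref{eq:W} equals
\[
b-12a+\epsilon^2(m-1)(m+2)+2a(\epsilon m+1-\omega)\Big(3+\epsilon(m-1)\frac{1-y}{1+ay}\Big),
\]
which is at least $\lambda_*+\epsilon^2(m^2+m-2)$. For $m=0,1$ take $W=(1-y)^{2-m}(1+y)^{2+m}(1+ay)^{-1}$. Then \eqref{eq:W} equals
\[
5b-10am+2a(3-am-\omega)\Big(2m-\frac{y+a}{1+ay}\Big).
\]
This is at least $5b-6a\ge\lambda_*$ if $m=0$, and at least $5\epsilon^2\ge\lambda_*+\epsilon^2$ if $m=1$.
\end{proof}

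\begin{prop}\label{prop:real}
Suppose that $\omega,\lambda$ are real, $\lambda\ge\inf\spec A(\omega)$, and $\cB>0$. Then $F(\omega,\lambda)\ne0$.
\end{prop}

\begin{proof}
If $\mu\ne0$, then $\mathfrak q$ is definite on $\cL_h$ and zero on $\cL_b$. So assume $\mu=0$. Then $K=\omega(1-\xi^2)$, where $\xi=r_+|x|\in[0,1]$. By \eqref{eq:HR},
\[
\Delta=(1-\xi)\big(1+\xi+\xi^2+br_+^{-2}\xi^2-a^2r_+^{-4}\xi^3\big)\ge(1-\xi^2)^2,
\]
and therefore
\begin{equation}\label{eq:KD}
K^2\le\omega^2\Delta\qquad\text{when }\mu=0.
\end{equation}
Lemma \ref{lem:ang} gives $\lambda\ge\lambda_*+\omega^2$. Hence $\Re V_\pm\ge V_*:=\lambda_*+\Delta^{-1}(\Delta')^2-\frac32\Delta''$.

Let $u_*=\Delta^{-1}(1+\sqrt a\,x)^2(1-2\sqrt a\,x)$. This function is positive on $(x_+,0]$ by \eqref{eq:HR}, and $u_*'(0)=0$. With $M_*=\frac12\sqrt a\,(1+a)^2$ we compute
\[
\Delta\big((\Delta u_*')'-V_*u_*\big)=6(M-M_*)x(1+ax^2)+3\sqrt a\,(1-a)^2x(1+\sqrt a\,x)^2 .
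\]
The mass $M$ increases with $r_+\ge\sqrt a$ and equals $M_*$ at $r_+=\sqrt a$. So the right hand side is negative on $(x_+,0)$. Writing $u=u_*\cdot(u/u_*)$ and integrating by parts, we obtain
\begin{equation}\label{eq:hardy}
\int_{x_+}^0\Delta|u'|^2+V_*|u|^2\,dx>0
\end{equation}
for every smooth $u\not\equiv0$ with $u(x_+)=0$.

Since $\cT$ is injective, the kernel of $L_+-\lambda$ on $\cX$ has dimension one, so it is spanned by $e_+$. By \eqref{eq:jet}, $e_+$ vanishes to second order at $x_+$. As $E$ is now smooth, both components of any $u\in\cL_h$ are smooth and vanish at $x_+$. If also $u\in\cL_b$, then $\sum_\pm\int\Delta|u_\pm'|^2+V_\pm|u_\pm|^2\,dx=0$. Taking the real part and using \eqref{eq:hardy}, we get $u=0$.
\end{proof}

\section{Resolvent estimates}

Throughout this section $R$ is a large parameter, and
\[
\delta=R^{-3},\qquad J=[x_+,x_++2\delta],\qquad I=[x_++\delta,0].
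\]
We allow arbitrary polynomial losses in $R$. Suppose that $F\ne0$. For $x'\in I$ and $\xi\in\mathbb C^4$, let $\bG(x,x')\xi$ be the vector $U(x)$ of the function which lies in $\cL_h$ for $x<x'$, lies in $\cL_b$ for $x>x'$, and for which $U$ jumps by $\xi$ at $x'$. At $x=x'$ we take the mean of the two limits.

Let $\Phi(x,x')$ be the transfer matrix for $U$, and let $\Pi$ be the projection onto $\cL_h$ along $\cL_b$, acting on $U(0)$. Then for $x\ne x'$,
\begin{equation}\label{eq:green}
\bG(x,x')=\Phi(x,0)\,(1_{\{x>x'\}}-\Pi)\,\Phi(0,x').
\end{equation}
In the variable $s=\int dx/\Delta$, the interval $I$ has length $O(\log R)$ and the equations read $\partial_s^2u_\pm=O(\Lambda^2)u_\pm$. Therefore
\begin{equation}\label{eq:gronwall}
|\Phi(x,x')|\le e^{C\Lambda\log R},\qquad x,x'\in I.
\end{equation}
We write $|\bG|$ for the supremum of $|\bG(x,x')|$ over $I\times I$, and $\Gamma$ for its integral.

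\subsection{Estimates near the horizon}

The first lemma is a crude form of the redshift estimate.

\begin{lem}\label{lem:red}
Let $\Im\omega\ge0$, $\Lambda\le R$, $w\in\cX$, and $f=(L_\pm-\lambda)w$. Then
\begin{align}
\sup_J|w'''|&\le C(R^2|\bj w|+\|f\|_{C^2}),\label{eq:red1}\\
\|w\|_{C^{j+1}}&\le C_jR^{N_j}(\|w\|_{L^1(I)}+\|f\|_{C^j}),\qquad j\ge2.\label{eq:red2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:diff}, $z=w^{(j+1)}$ solves $\Delta z'+\rho z=g$, with $\Re\rho\ge c$ on $J$ and $|g|\le C_j(R^2\|w\|_{C^j(J)}+\|f\|_{C^j})$. At a maximum of $|z|$ on $J$ we have $\Re(\Delta z'\bar z)\ge0$. Hence
\begin{equation}\label{eq:maxp}
\sup_J|z|\le C\sup_J|g| .
\end{equation}
For $j=2$, use $\|w\|_{C^2(J)}\le C|\bj w|+C\delta\sup_J|w'''|$ and $R^2\delta\ll1$ to obtain \eqref{eq:red1}. The quadratic Taylor polynomial of $w$ at $x_+$ has norm at least $c\delta^3|\bj w|$ in $L^1(I\cap J)$, and the remainder has norm at most $C\delta^4\sup_J|w'''|$. So $|\bj w|\le C\delta^{-3}\|w\|_{L^1(I)}+C\|f\|_{C^2}$, and \eqref{eq:red2} follows on $J$ by induction from \eqref{eq:maxp}. On $I$ it follows from the equation by interpolation, since $\Delta\ge c\delta$ there.
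\end{proof}

\begin{lem}\label{lem:reduce}
If $\Im\omega\ge0$, $\Lambda\le R$, $F\ne0$, and $|\bj e_+|\ge c$, then
\[
\|G(\omega,\lambda)\|\le R^{N+C\Im\omega}(1+\Gamma).
\]
\end{lem}

\begin{proof}
Let $w=Gf$ with $\|f\|_{C^2}=1$. Subtract a multiple of $e_\pm$ from $w_\pm$ to obtain $\tilde w_\pm$ with $\bj\tilde w_\pm\perp\bj e_\pm$. The two singular values of $\mathbf R_\pm$ have product $|\bj e_\pm|$ and are $O(R^2)$. So $|\bj\tilde w_\pm|\le CR^2$, and $\|\tilde w\|_{C^3(J)}\le R^N$ by \eqref{eq:red1}.

Let $\chi$ be a cutoff at scale $\delta$, supported in $J$ and equal to one on $[x_+,x_++\delta]$. Then $w-\chi\tilde w$ solves the radial problem with a source supported in $I$ and bounded by $R^N$. It is therefore given on $I$ by integration against $\bG$. Since $|E|^{\pm1}\le R^{C\Im\omega}$ on $I$, the claim follows from \eqref{eq:red2} and the equation.
\end{proof}

\subsection{Two regimes with polynomial bounds}

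\begin{lem}\label{lem:nt}
Let $K_0$ be a real quadratic polynomial and $0\le\theta\le1$. Suppose that on $[x_+,0]$,
\[
C_0^{-1}\le K_0\le C_0,\quad K_0^2-\theta\Delta\ge C_0^{-1},\quad|K-\omega K_0|\le C_0,\quad|\lambda-\theta\omega^2|\le C_0|\omega| .
\]
If $\Im\omega\ge0$ and $|\omega|$ is large, then $F\ne0$ and $|\bG|\le e^{C\Lambda\log R}$. If in addition $\omega$ is real and $\theta=0$, then $|\bG|\le(\Lambda R)^N$. The constants depend on $C_0$.
\end{lem}

\begin{proof}
Set $p=(K_0^2-\theta\Delta)^{1/2}$ and $\eta_0=\theta/(K_0+p)$, so that $\Delta\eta_0=K_0-p$. Write $e_\pm=\tilde w\exp\int(i\omega\eta_0+\eta_1)\,dx$. In the equation for $\tilde w$, the coefficient of $\tilde w$ has no term of order $\omega^2$. Its term of order $\omega$ is $\omega(g-2ip\eta_1)$, where $g$ is bounded in $C^\infty$ and independent of $\eta_1$. Taking $\eta_1=g/(2ip)$, we get
\[
p^{-1}\Delta\tilde w''+(-2i\omega+\rho_1)\tilde w'+\rho_0\tilde w=0,
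\]
with $\rho_0,\rho_1$ bounded in $C^\infty$.

Differentiate $j$ times, where $j$ is so large that $j(\Delta/p)'+\Re\rho_1\ge1$ near $x_+$. Since $\Re(-2i\omega)\ge0$, the argument for \eqref{eq:maxp} near $x_+$ and Gronwall's inequality elsewhere give $\|\tilde w\|_{C^{j+1}}\le C\|\tilde w\|_{C^j}$. The equation then shows that
\[
|\omega|\,\|\tilde w'\|_{C^{j-1}}\le C\|\tilde w\|_{C^{j+1}}\le C\big(\|\tilde w\|_{C^0}+\|\tilde w'\|_{C^{j-1}}\big).
\]
For large $|\omega|$ we have $e_\pm\not\equiv0$, so $\tilde w$ has no zeros and $\tilde w'/\tilde w=O(|\omega|^{-1})$. The corresponding solutions of \eqref{eq:schr} thus satisfy
\[
u_\pm'(0)/u_\pm(0)=-i\omega p(0)+O(1).
\]
The sum of these two numbers has modulus comparable to $|\omega|$. Hence $F\ne0$ and $|\Pi|\le C|\omega|$, and we apply \eqref{eq:green} and \eqref{eq:gronwall}.

If $\omega$ is real and $\theta=0$, then $\partial_s^2u_\pm+\omega^2K_0^2u_\pm=O(\omega)u_\pm$. So $|\partial_su_\pm|^2+\omega^2K_0^2|u_\pm|^2$ has bounded logarithmic derivative in $s$, and $|\Phi|\le(\Lambda R)^N$ on $I\times I$.
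\end{proof}

\begin{lem}\label{lem:coercive}
Suppose that $F\ne0$. Suppose there is $\zeta\in\mathbb C$ with $|\zeta|=1$ and $\Re\zeta\ge0$, such that $\Re(\zeta V_\pm)\ge1$ on $I$, and $\Re(\zeta u_\pm'\bar u_\pm)\ge0$ at $x_++\delta$ for all $u\in\cL_h$. Then $|\bG|\le(\Lambda R)^N$.
\end{lem}

\begin{proof}
Subtract from the function defining $\bG(\cdot,x')\xi$ a function which has the same jump, is smooth on either side of $x'$, and is supported in the longer component of $I\setminus\{x'\}$, away from $\partial I$. The difference $u\in H^2(I)$ has the same Cauchy data on $\partial I$, and solves $(\Delta u_\pm')'-V_\pm u_\pm=g_\pm$ with $|g|\le(\Lambda R)^N|\xi|$. Multiply by $\zeta\bar u_\pm$, integrate, and sum. The boundary terms at $x=0$ cancel, and those at $x_++\delta$ have a good sign. So $\|u\|_{L^2}\le\|g\|_{L^2}$, and the equation gives the pointwise bound.
\end{proof}

This lemma applies high in the upper half-plane. Let $\lambda$ be as in \eqref{eq:range}, let $\Im\omega\ge C_*(1+|m|)$, and take $\zeta=i\bar\omega/|\omega|$. Then
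\[
\Delta V_\pm=\Delta\lambda_0-\omega^2\big((1+a^2x^2)^2-\theta\Delta\big)+O\big((1+|m|)|\omega|\big).
\]
If $C_*$ is large, \eqref{eq:timelike} gives
\begin{equation}\label{eq:top}
\Re(\zeta\Delta V_\pm)\ge c|\omega|\Im\omega\ge1+\Delta\qquad\text{on }(x_+,0].
\end{equation}
Moreover, $|E|$ vanishes to high order at $x_+$. For $u\in\cL_h$, the quantity $\Re(\zeta\Delta u_\pm'\bar u_\pm)$ therefore increases from zero. So $|\bG|\le(\Lambda R)^N$ wherever $F\ne0$ in this region.

\subsection{Absence of poles}

To avoid spectral theory for the non-self-adjoint operator $A(\omega)$, we truncate it. For each $m$, let $\pi_n$ be the projection onto the first $n$ eigenfunctions of $A_0$ with azimuthal number $m$. Set
\[
A^n(\omega)=\pi_nA(\omega)\pi_n,
\]
acting on the range of $\pi_n$. We call $(\omega,\lambda)$ a \emph{spectral point} if $\Im\omega\ge0$ and $\lambda\in\spec A^n(\omega)$. Sums over $\lambda$ are taken over this spectrum, with multiplicity. Spectral points satisfy \eqref{eq:range}. If $\omega$ is real, then $\lambda\ge\inf\spec A(\omega)\ge-C\Theta$. Finally,
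\begin{equation}\label{eq:count}
\#\{\lambda\in\spec A^n(\omega):\Lambda\le\rho\}\le C\rho^2 .
\end{equation}
Indeed, $\|A(\omega)-A_0\|\le C\Theta^2$. By Schur triangularization, $l$ such eigenvalues give an orthonormal set of $l$ vectors with $\langle A_0\psi,\psi\rangle\le C\rho^2$, and Weyl's law for $A_0$ gives $l\le C\rho^2$.

\begin{lem}\label{lem:types}
There exist $c_1>0$ and $n_0$ such that for $n\ge n_0$ and all $m$, every real spectral point is of one of the following types:
\begin{enumerate}
\item[(I)] $\cB\ge c_1$;
\item[(II)] Lemma \ref{lem:nt} applies with $\theta=0$, $K_0=K/\omega$, and a fixed $C_0$.
\end{enumerate}
The constants are uniform for black hole parameters in a compact set.
\end{lem}

\begin{proof}
By \eqref{eq:B}, $\cB\ge1$ if $\lambda\ge C_1\Theta$ with $C_1$ large. So assume $\lambda\le C_1\Theta$. Since $0<D\le1$, we have $A(\omega)\ge\min_y(H+D')^2-C\Theta$. Hence $H(y)=O(\Theta^{1/2})$ for some $y$. This means that
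\[
\Xi m=a\omega(1-y^2)+O(\Theta^{1/2}),\qquad K=\omega(1+a^2x^2y^2)+O(\Theta^{1/2}).
\]
If $\Theta$ is large, it follows that $|\omega|\ge c\Theta$, and the point is of type II.

The remaining points have bounded $\Lambda$, so the normalized eigenvectors $\psi$ are bounded in $H^2$. Then $(A(\omega)-\lambda)\psi=(1-\pi_n)(A(\omega)-A_0)\psi$ tends to zero in $L^2$, uniformly as $n\to\infty$. So $\lambda$ is close to $\spec A(\omega)$, and Lemma \ref{lem:Bpos} and compactness show that the point is of type I.
\end{proof}

\begin{prop}\label{prop:nopoles}
If $n_0$ is large and $n\ge n_0$, then $F\ne0$ at every spectral point.
\end{prop}

\begin{proof}
Deform the parameters $(r_+,a)$ along straight lines to $(r_+,0)$ and then to $(1,0)$. This preserves \eqref{eq:HR}. Choose $n_0$ as in Lemma \ref{lem:types} for the whole path, and fix $m$ and $n\ge n_0$. The function
\[
\det F(\omega,A^n(\omega))=\prod_\lambda F(\omega,\lambda)
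\]
is holomorphic near $\{\Im\omega\ge0\}$. It is continuous along the path, because the eigenvalues of $A_0$ are simple for fixed $m$. It has no real zeros, by Lemmas \ref{lem:types} and \ref{lem:nt} and Proposition \ref{prop:real}.

In \eqref{eq:range} we now have $\lambda_0\le C_{m,n}$. So Lemma \ref{lem:nt} applies for large $|\omega|$ with $K_0=1+a^2x^2$, by \eqref{eq:timelike}, and the zeros stay in a bounded set. The number of zeros with $\Im\omega>0$ is therefore constant along the path. At the endpoint $a=0$, $r_+=M=1$, the eigenvalues of $A^n(\omega)$ are eigenvalues of $A(\omega)=A_0$. A zero would then give a smooth growing mode, which is excluded by the result quoted in Section \ref{sect:system}.
\end{proof}

From now on $n\ge n_0$. Constants are independent of $m$ and $n$ unless indicated.

\subsection{Estimating the resolvent pointwise}

\begin{prop}\label{prop:point}
Let $(\omega,\lambda)$ be a real spectral point with $\Lambda\le R$. Then either $\|G(\omega,\lambda)\|\le R^N$, or the point is of type I and
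\begin{equation}\label{eq:bad}
|\mu|\ge R^{-9},\qquad|\bG|\le e^{CR\log R},\qquad\|G(\omega,\lambda)\|\le R^N(1+\Gamma).
\end{equation}
\end{prop}

\begin{proof}
At points of type II, $|\sigma|\ge c$, and Lemmas \ref{lem:reduce} and \ref{lem:nt} give $\|G\|\le R^N$. Points of type I with bounded $\Lambda$ lie in a compact set on which Proposition \ref{prop:real} applies, so $G$ is bounded there. We may thus assume that the point is of type I and that $\Lambda$ is large.

If $|\mu|\le1$, then $A(\omega)\ge A(m\omega_+)-C\Theta|\mu|$. Lemma \ref{lem:ang} gives $\lambda\ge c\Lambda^2$, and so $|e_+''(x_+)|\ge1$ by \eqref{eq:jet}. If $|\mu|\ge1$, then $|e_+(x_+)|\ge c$. In both cases Lemma \ref{lem:reduce} gives $\|G\|\le R^N(1+\Gamma)$.

$(1)$ Suppose that $|\mu|\le R^{-9}$. By \eqref{eq:KD},
\[
\Re V_\pm\ge\lambda-(m\omega_+)^2-C\qquad\text{on }I.
\]
By Lemma \ref{lem:ang}, the right hand side is at least $(1-a)^2|m|-C$. If $m$ is bounded, it is large because $\lambda$ is. So $\Re V_\pm\ge1$.

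Next, $e_+(x_+)$ and $e_+'(x_+)$ are $O(R^{-7})$ by \eqref{eq:jet}. Taylor's formula and \eqref{eq:red1} then give $e_+'/e_+=(2+o(1))\delta^{-1}$ at $x_++\delta$, as $R\to\infty$. The components of $\bj e_-$ are $O(1)$, $O(R^2)$, $O(R^4)$, and the first is bounded below. So $e_-'/e_-=O(R^2)$ at the same point. Hence $\Re(u_\pm'/u_\pm)=(1+o(1))\delta^{-1}$ there, for $u_\pm=\Delta^{\mp1}Ee_\pm$. Lemma \ref{lem:coercive} applies with $\zeta=1$, and $\|G\|\le R^N$.

$(2)$ Suppose that $|\mu|\ge R^{-9}$. By \eqref{eq:red1} and \eqref{eq:gronwall}, the Cauchy data of $e$ and $\cT e$ at $x=0$ are bounded by $e^{CR\log R}$. Lemma \ref{lem:flux} therefore gives
\[
|\mathfrak q(u)|\ge e^{-CR\log R}\,|U(0)|^2,\qquad u\in\cL_h .
\]
If $U(0)=\Pi\xi$, then $\mathfrak q$ vanishes on $\xi-U(0)$, so $|\mathfrak q(u)|\le R^N|\xi|\,(|\xi|+|U(0)|)$. Thus $|\Pi|\le e^{CR\log R}$, and \eqref{eq:green} finishes the proof.
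\end{proof}

\subsection{Estimating the resolvent in the mean}

The next proposition is the main step.

\begin{prop}\label{prop:mean}
Let $|m|\le R$, and let $Z$ be the set of real spectral points of type I with $\Lambda\le R$ which satisfy \eqref{eq:bad}. Then for distinct interior points $x_1,x_2$ of $I$,
\[
\int_{\mathbb R}\ \sum_{\lambda:\,(\omega,\lambda)\in Z}|\bG(x_1,x_2)|\,d\omega\le R^N .
\]
\end{prop}

\begin{proof}
Fix unit vectors $\xi_1,\xi_2\in\mathbb C^4$ and define
\[
h(\omega,\lambda)=\sum_{i,j=1}^2\xi_i^*\,\bQ(x_i)\,\bG(x_i,x_j)\,\xi_j,\qquad g(\omega,\lambda)=-\mu\,e^{-(\lambda+\omega^2)/R^2}\,h(\omega,\lambda).
\]
By Proposition \ref{prop:nopoles}, these functions are holomorphic near every spectral point. We study $g$ over the strip $0\le\Im\omega\le Y$, where $Y=2C_*R$.

$(1)$ \emph{The sign.} Consider a real point of type I, and let $U=\sum_j\bG(\cdot,x_j)\xi_j$. The function $U^*\bQ U$ is constant away from $x_1,x_2$. At $x_i$ it jumps by $2\Re\xi_i^*\bQ(x_i)U(x_i)$. By Lemma \ref{lem:flux}, it vanishes near $x=0$, and its product with $\mu$ is nonnegative near $x_++\delta$. Adding the jumps, we find
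\begin{equation}\label{eq:sign}
\Re g\ge0\qquad\text{at real spectral points of type I.}
\end{equation}

$(2)$ \emph{The rest of the boundary.} By \eqref{eq:range}, at spectral points over the strip,
\[
\Re(\lambda+\omega^2)\ge c\Lambda^2-CR^2 .
\]
On the line $\Im\omega=Y$, and at real points of type II, we have $|\bG|\le(\Lambda R)^N$. Combining this with \eqref{eq:count}, we find a number $P\le R^N$ such that on each of these two sets,
\begin{equation}\label{eq:P}
|g|\le P,\qquad\int\sum_\lambda|g|\,d\Re\omega\le P .
\end{equation}
Here a point of both types is counted as type I. Furthermore, Lemma \ref{lem:nt} applies as $|\Re\omega|\to\infty$, with constants depending on $m$ and $n$. So $g$ decays like a Gaussian at the ends of the strip.

$(3)$ \emph{The maximum principle.} The matrix $\exp(-g(\omega,A^n(\omega)))$ is holomorphic in $\omega$, so its spectral radius is subharmonic. By \eqref{eq:sign} and \eqref{eq:P}, it follows that $\Re g\ge-P$ at all spectral points over the strip. For $S\ge2P$, the function
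\[
\Psi(\omega)=\sum_\lambda\log\big(1+g(\omega,\lambda)/S\big)=\operatorname{tr}\log\big(1+g(\omega,A^n(\omega))/S\big)
\]
is therefore holomorphic in the strip. By Cauchy's theorem and \eqref{eq:P},
\[
\int_{\mathbb R}\Re\Psi\,d\omega=\int_{\mathbb R}\Re\Psi(\omega+iY)\,d\omega\le P/S .
\]
The points of type II contribute at least $-2P/S$ to the left hand side. At points of type I, \eqref{eq:sign} gives $\log|1+g/S|\ge\frac12\log(1+|g|^2/S^2)$. Hence
\begin{equation}\label{eq:weak}
\int_{\mathbb R}\#\{\lambda\text{ of type I}:|g(\omega,\lambda)|>S\}\,d\omega\le9P/S,\qquad S\ge2P .
\end{equation}

$(4)$ \emph{Conclusion.} On $Z$ we have $|g|\le e^{CR\log R}$, and by \eqref{eq:count} the total length of $Z$ is $O(R^3)$. Integrating \eqref{eq:weak} over $2P\le S\le e^{CR\log R}$ gives
\[
\int_{\mathbb R}\sum_{Z}|g|\,d\omega\le CPR^3+CPR\log R\le R^N .
\]
Also $|h|\le CR^9|g|$ on $Z$. Replacing $\xi_1$ by $i^l\xi_1$ for $l=0,1,2,3$ and taking a linear combination isolates the term $\xi_1^*\bQ(x_1)\bG(x_1,x_2)\xi_2$. Finally, $|\bQ(x_1)^{-1}|\le R^N$ on $Z$ by \eqref{eq:Q}.
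\end{proof}

The resolvent estimates can now be summarized as follows.

\begin{theo}\label{thm:res}
There exist $C,N,n_0,R_0$ such that the following holds for $n\ge n_0$, $m\in\mathbb Z$, and $R\ge R_0$. The operator $G$ is holomorphic near every spectral point. At real spectral points with $\Lambda\le R$ we have $\|G(\omega,\lambda)\|\le e^{CR\log R}$, and
\[
\int_{\mathbb R}\ \sum_{\lambda:\,\Lambda\le R}\|G(\omega,\lambda)\|\,d\omega\le R^N .
\]
\end{theo}

\begin{proof}
Integrate Proposition \ref{prop:mean} over $(x_1,x_2)\in I\times I$, and combine the result with Propositions \ref{prop:nopoles} and \ref{prop:point} and with \eqref{eq:count}.
\end{proof}

\section{From resolvent estimates to decay}

The integral bound in Theorem \ref{thm:res} controls high frequencies uniformly in time, while the exponential bound makes low frequencies decay. We first have to write the solution as an integral over real frequencies.

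\subsection{The truncated solution}

Let $w$ be a smooth solution. Choose $\chi\in C^\infty(\mathbb R)$ equal to zero on $(-\infty,\frac14]$ and to one on $[\frac34,\infty)$. Since $t_*=t$ near $x=0$, the function $\chi(t_*)w$ satisfies \eqref{eq:bc}. The source $f_\pm=(L_\pm-A)(\chi w_\pm)$ is supported in $\{0\le t_*\le1\}$, where it is controlled by \eqref{eq:wp}.

For each $m$, let $\hat f(\omega)$ be the Fourier--Laplace transform in $v$ of the component of $f$ with azimuthal number $m$. Define
\begin{equation}\label{eq:Wn}
\hat w_n(\omega)=G(\omega,A^n(\omega))\,\pi_n\hat f(\omega),\qquad W_n=\frac1{2\pi}\sum_m\int_{\mathbb R}e^{-i\omega v}\,\hat w_n(\omega)\,d\omega .
\end{equation}
For real $\omega$ we have $\hat w_n=\sum_\lambda\big(G(\omega,\lambda)\langle\hat f,\psi\rangle\big)\psi$, where $\psi$ runs over an orthonormal basis of eigenvectors of $A^n(\omega)$.

\begin{lem}\label{lem:high}
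For each $j$ there is $N_j$ with the following property. For all $k\ge0$ and $R\ge1$, the terms of \eqref{eq:Wn} with $\Lambda\ge R$ converge absolutely in $C^j$, uniformly for $v\in\mathbb R$, with total norm at most
\[
C_{jk}R^{-k}\|w(0)\|_{k+N_j}.
\]
\end{lem}

\begin{proof}
Define the Sobolev spaces on the sphere using $A_0$, so that $\pi_n$ is a contraction on each of them. We have $A_0\psi=\lambda\psi-\pi_n(A(\omega)-A_0)\psi$, and $A(\omega)-A_0$ has norm at most $C_s\Theta^2$ on $H^s$. By induction, $\|\psi\|_{H^{2l}}\le C_l\Lambda^{2l}$. In the same way, $\|\psi\|_{H^{-2l}}\le C_l\lambda^{-l}$ when $\lambda\ge C_l\Theta^2$. Using this for such $\lambda$, and integrating by parts in $v$ and $\phi$ otherwise, we get
\[
\|\langle\hat f,\psi\rangle\|_{C^j([x_+,0])}\le C_{jk}\Lambda^{-k}\|w(0)\|_{k+j+N}.
\]
By \eqref{eq:red2}, the norm of $G$ from $C^j$ to $C^{j+1}$ is at most $C_j\Lambda^{N_j}(1+\|G\|)$ for $j\ge2$. Now apply Theorem \ref{thm:res} on each dyadic range of $\Lambda$, and sum over $|m|\le\Lambda$ and over the dyadic ranges.
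\end{proof}

\begin{lem}\label{lem:limit}
As $n\to\infty$, $W_n\to\chi w$ in the sense of distributions in $\{x_+<x<0\}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:high} the $W_n$ are uniformly bounded, so it suffices to treat each $m$ separately. Choose $Y\ge C_*(1+|m|)$ larger than the growth rate of $\|w(\tau)\|_4$ in \eqref{eq:wp}. The same rate applies to all the solutions $\partial_v^lw$. So the transform $\hat w(\omega)$ of $\chi w$ exists on the line $\Im\omega=Y$, and decays rapidly along it.

On this line pass to the variables of \eqref{eq:schr}, writing $u$ and $u_n$ for the functions corresponding to $\hat w$ and $\hat w_n$. Inequality \eqref{eq:top} holds on the numerical range of $A^n(\omega)$. So the integration by parts in Lemma \ref{lem:coercive}, now over $(x_+,0)$, bounds a solution of the truncated problem by its source, in $L^2(\Delta^{-1}dx\,dy\,d\phi)$. The difference $\pi_nu-u_n$ solves that problem with source $\pi_n(A(\omega)-A_0)(1-\pi_n)u$. Hence
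\[
\|\pi_nu-u_n\|\le C|\omega|^2\,\|(1-\pi_n)u\| .
\]
By dominated convergence, the inverse transform of $\hat w_n$ along $\Im\omega=Y$ converges to the $m$th component of $\chi w$.

It remains to move the contour, for fixed $n$. By Theorem \ref{thm:res}, $\hat w_n$ is holomorphic near the strip $0\le\Im\omega\le Y$. For large $|\omega|$ in the strip, write $G(\omega,A^n(\omega))$ as a Cauchy integral over the curve at distance one from the numerical range of $A^n(\omega)$. Lemmas \ref{lem:nt} and \ref{lem:reduce} apply on and inside this curve, and give
\[
\|\hat w_n(\omega)\|\le e^{C_{m,n}|\omega|\log|\omega|}.
\]
So the contour can be moved to the real axis after inserting the factor $e^{-\varepsilon\omega^2}$. Both integrals converge absolutely without this factor, and we let $\varepsilon\to0$.
\end{proof}

\subsection{Logarithmic decay}

We come to the main result. The case $k=0$ is uniform boundedness.

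\begin{theo}\label{thm:decay}
Let $0\le a<1$ and $r_+>0$ satisfy the Hawking--Reall bound $a\le r_+^2$. For every $j\ge0$ there exists $N_j$, and for every $k\ge0$ there exists $C_{jk}$, such that each smooth solution $w$ of the Teukolsky system \eqref{eq:teuk}, \eqref{eq:bc} satisfies
\[
\|w(\tau)\|_j\le\frac{C_{jk}}{(\log(2+\tau))^{k}}\,\|w(0)\|_{k+N_j},\qquad\tau\ge0 .
\]
\end{theo}

\begin{proof}
By \eqref{eq:wp} we may assume that $\tau$ is large. By Lemma \ref{lem:limit} it suffices to estimate $W_n$ on the slab $\{|t_*-\tau|<1\}$, uniformly in $n$.

Let $\chi_0\in C_c^\infty(\mathbb R)$ equal one on $[-1,1]$, and set $\chi_R=\chi_0((\omega^2+m^2+\lambda)/R^2)$. At real spectral points, $\chi_R=1$ for $\Lambda\le R/C$ and $\chi_R=0$ for $\Lambda\ge CR$. Inserting $\chi_R$ and $1-\chi_R$ into \eqref{eq:Wn}, write $W_n=W^{\rm low}+W^{\rm high}$. By Lemma \ref{lem:high}, uniformly in $v$,
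\begin{equation}\label{eq:split}
\|W^{\rm high}\|_{C^j}\le C_{jk}R^{-k-1}\|w(0)\|_{k+N_j},\qquad\|W^{\rm low}\|_{C^j}\le C_j\|w(0)\|_{N_j}.
\end{equation}

The radial problem, including its boundary conditions, depends affinely on $(\omega,\lambda)$, with bounded coefficients. By Theorem \ref{thm:res} and a Neumann series, $G$ is holomorphic and bounded by $e^{CR\log R}$ within distance $e^{-CR\log R}$ of the real spectral points with $\Lambda\le CR$. Multiply $\chi_RG$ by a cutoff to this neighborhood. We obtain a smooth operator-valued function $\tilde G$ on $\mathbb R^2$, supported in $\{\Lambda\le CR\}$, which agrees with $\chi_RG$ at real spectral points. Its derivatives of order at most four are bounded by $e^{CR\log R}$.

Express $\tilde G(\omega,A^n(\omega))$ through the Fourier transform of $\tilde G$ in $\lambda$, and use
\[
\|\partial_\omega e^{isA^n(\omega)}\|\le|s|\,\|\partial_\omega A(\omega)\|\le C|s|R .
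\]
It follows that
\[
\sup_x\big\|\partial_\omega\big(\tilde G(\omega,A^n(\omega))\,\pi_n\hat f(\omega)\big)\big\|_{L^2(\mathbb S^2)}\le e^{CR\log R}\|w(0)\|_N .
\]
One integration by parts in $\omega$ bounds the $L^2$ norm of $W^{\rm low}$ on the slab by $\tau^{-1}e^{C'R\log R}\|w(0)\|_N$.

Choose $R$ so that $C'R\log R=\frac12\log\tau$. Interpolating with the second bound in \eqref{eq:split}, we find that on the slab
\[
\|W^{\rm low}\|_{C^j}\le C_j\tau^{-1/4}\|w(0)\|_{N_j}.
\]
Finally, $R\ge c\log\tau/\log\log\tau$, so $R^{-k-1}\le C_k(\log\tau)^{-k}$. The first bound in \eqref{eq:split} completes the proof.
\end{proof}

\end{document}
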